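\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{assu}{Assumption}
\newtheorem{alg}{Procedure}

\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\hmu}{\hat\mu}
\newcommand{\hG}{\widehat\Gamma}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dev}{dev}

\title{Generic Minimax Optimality of Greedy Regression Trees,\\ with Application to Random Forests}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
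Greedy splitting can fail, and existing convergence guarantees for CART in high dimensions assume that the regression function has a structure that prevents this. We show that failure is the exception. In every anisotropic H\"older space with exponents below one, there is an open and dense set of regression functions on which unmodified CART and bagged CART attain the minimax rate, with no extra logarithmic factor. This holds in supremum norm in the presence of polynomially many irrelevant features, without knowledge of the smoothness, and in mean squared error in fixed dimension. We also give a smoothed analysis. If the main effects of an arbitrary H\"older or Lipschitz function are randomly perturbed by an amount $\sigma$, then CART is minimax up to a factor polynomial in $1/\sigma$ and $\log n$. Both results rest on a proof that the sufficient impurity decrease condition is generic, exactly in the first case and up to logarithms in the second, simultaneously for all smooth designs. As consequences, tree leaves yield confidence bands for the regression function itself, the greedy tree is within a constant factor of the best tree of its size, and Breiman's forests converge at a polynomial rate under general dependence between features.
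\end{abstract}

\section{Introduction}

Regression trees \cite{BFOS} and random forests \cite{Breiman} are standard tools for prediction with many features. Optimal trees are NP-hard to find \cite{HR}, so trees are grown greedily, one split at a time. The adaptive concentration bounds of Wager and Walther \cite{WW} show that the leaf averages of a balanced tree are close to their population counterparts, however its splits were chosen. They leave open whether greedy splits are any good. In the worst case they are not, since a pure interaction gives no signal to any single split. Positive results have therefore assumed that the regression function is monotone \cite{WW}, is additive \cite{SBV,KT}, or has sufficient impurity decrease \cite{CVFL,MW,XCT}. Wager and Walther expected that their assumption could be substantially relaxed. It has remained unclear whether greedy splitting works for a typical regression function or only for special ones.

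\paragraph{Theoretical framework.}
We fix a smoothness class and ask how large a part of it CART estimates at the minimax rate. We measure size in two ways. A set is topologically large if it is open and dense. It is large in the sense of smoothed analysis \cite{ST} if a small random perturbation of any function falls in it. The property we track is \emph{visibility}: in every box, some split reveals a fixed fraction of the largest variation that the smoothness class allows there.

The difficulty is that CART chooses its boxes after seeing the data. Visibility must therefore hold for a continuum of boxes at once, and it must survive averaging over their cross-sections, which is how interactions hide. We show that a small perturbation creates, at every scale, a contrast in one coordinate whose sign is the same for all values of the other coordinates. No averaging can cancel it. In this sense a generic function satisfies a multiscale form of the monotonicity assumption of \cite{WW}.

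\paragraph{Main results.}
Suppose that the regression function depends on $q$ of $d$ features, with H\"older exponents $\beta_1,\dots,\beta_q<1$, and let $\kappa=\sum_j1/\beta_j$. On an open and dense set of such functions, CART with the usual impurity threshold has uniform error of order $(\log(nd)/n)^{1/(2+\kappa)}$. When $d$ is at most polynomial in $n$, this is the minimax rate even for a statistician who is told the relevant features and the exponents. With a tuned leaf size and fixed $d$, the mean squared error has the minimax order $n^{-2/(2+\kappa)}$. Up to logarithms, the same rates hold for almost every function, including in the Lipschitz case. We use no sample splitting and impose no balance constraint on the splits, and the trees may be grown on bootstrap samples.

\paragraph{Outline.}
Section~\ref{sec:main} states and discusses these results. Section~\ref{sec:forests} treats dependent features, feature subsampling and smooth regression functions. Section~\ref{sec:theory} develops the tools, and Section~\ref{sec:lower} gives matching lower bounds. The remaining proofs are in the appendix.

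\section{Generic Minimax Optimality}\label{sec:main}

We observe $n$ independent copies of $(X,Y)$, with $X\in[0,1]^d$ and $|Y|\le M$ for some $M\ge1$. The regression function is $f(x)=\E[Y\mid X=x]$, and $\mu$ is the law of $X$.

\subsection{A Review of Greedy Splitting}

A tree is grown either on the sample or on a bootstrap resample of size $n$. Let $\hmu(A)$ be the fraction of these observations that fall in a box $A$, counted with multiplicity, and let $\bar Y_A$ be their mean response. Put $\bar f_A=\E[Y\mid X\in A]$. A split divides $A$ into $A_-=A\cap\{x_j\le\tau\}$ and $A_+=A\cap\{x_j>\tau\}$. Its empirical and population \emph{gains} are
\[
\hG=\sqrt{\frac{\hmu(A_-)\hmu(A_+)}{\hmu(A)}}\,\bigl|\bar Y_{A_+}-\bar Y_{A_-}\bigr|,\qquad
\Gamma=\sqrt{\frac{\mu(A_-)\mu(A_+)}{\mu(A)}}\,\bigl|\bar f_{A_+}-\bar f_{A_-}\bigr|.
\]
A gain is zero if a child has mass zero. Thus $\hG^2$ is the decrease in training error, and $\Gamma^2$ is the decrease in squared approximation error.

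\begin{alg}[CART]
Fix $\lambda\ge0$ and $k\ge1$, and start from the node $[0,1]^d$. At each node, maximize $\hG$ over all splits that leave at least $k$ observations in each child, breaking ties arbitrarily. If such a split exists and $\hG^2\ge\lambda$, make it and recurse. Otherwise the node is a leaf. Output $T(x)=\bar Y_{L(x)}$, where $L(x)$ is the leaf containing $x$.
\end{alg}

We study the \emph{threshold rule} ($k=1$, $\lambda>0$) and the \emph{leaf-size rule} ($\lambda=0$). A forest $H$ is the average of any number of trees, each grown on its own bootstrap resample. Except in Theorem~\ref{thm:mtry}, every node examines all features.

\subsection{Minimax Bounds for Typical Functions}

Fix $q\ge1$, $\beta\in(0,1]^q$ and $\zeta\ge1$, and put $\kappa=\sum_j1/\beta_j$. Let $\cH$ be the Banach space of functions on $[0,1]^q$ with finite norm
\[
\|f\|=\sup|f|+\max_j\,\sup\frac{|f(z)-f(z')|}{|z_j-z_j'|^{\beta_j}},
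\]
where $z$ and $z'$ differ only in coordinate $j$. Let $\cP$ be the set of densities $p$ on $[0,1]^q$ such that $\zeta^{-1}\le p\le\zeta$ and, for each $j$, both $p$ and $\partial_jp$ are $\zeta$-Lipschitz in $z_j$.

\begin{assu}[Sparse signal and smooth design]\label{as:design}
After a relabeling unknown to the algorithm, $X=(Z,U)$ with $Z\in[0,1]^q$. The regression function depends only on $Z$ and belongs to $\cH$. The conditional density of $Z$ given $U$ always lies in $\cP$.
\end{assu}

The law of the irrelevant features $U$ is arbitrary, and the noise may be heteroskedastic. The next condition is part of the sparsity assumption of \cite{WW}. We remove it in Section~\ref{sec:forests}.

\begin{assu}[Independent irrelevant features]\label{as:indep}
$U$ is independent of $Z$.
\end{assu}

\begin{defi}[Visibility]
A box $B\subseteq[0,1]^q$ with widths $w_j>0$ has \emph{radius} $\rho(B)=\max_jw_j^{\beta_j}$. For $p\in\cP$, let $Z$ have density proportional to $p$ on $B$, and set
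\[
G_f(B,p)=\max_{j,\tau}\sqrt{\pi_-\pi_+}\;\bigl|\E[f(Z)\mid Z_j>\tau]-\E[f(Z)\mid Z_j\le\tau]\bigr|,
\]
where $\pi_-$ and $\pi_+$ are the probabilities of the two sides. For $K\ge1$, we call $f$ \emph{$K$-visible above $r$} if $G_f(B,p)\ge\rho(B)/K$ for all $p\in\cP$ and all $B$ with $\rho(B)\ge r$. If $r=0$, we call $f$ \emph{$K$-visible}. Let $\cV\subseteq\cH$ be the set of functions that are $K$-visible for some $K$.
\end{defi}

Throughout, $C$ and $c$ are positive constants that depend only on $q,\beta,\zeta,M$ and an upper bound $F\ge1$ on $\|f\|$. The exponent $a$ depends only on $q$ and $\beta$. All three may change from line to line. We assume $n\ge n_0$, where $n_0$ depends on the same quantities as $C$.

\begin{theo}\label{thm:main}
If all $\beta_j<1$, then $\cV$ is open and dense in $\cH$, and each of its elements has a neighborhood on which $K$ can be held fixed. For any $\beta$, if Assumptions~\ref{as:design} and~\ref{as:indep} hold and $f$ is $K$-visible, then the following hold.
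\begin{enumerate}
\item[(a)] Use the threshold rule with $\Lambda\log(nd)/n\le\lambda\le1$, where $\Lambda$ depends only on $q$ and $M$. With probability at least $1-(nd)^{-2}$, the tree splits only on relevant features and
\[
\sup_{x}|T(x)-f(x)|\le CK^a\lambda^{1/(2+\kappa)}.
\]
Moreover, $\E\sup_x|H(x)-f(x)|^2\le CK^a\lambda^{2/(2+\kappa)}$.
\item[(b)] Suppose that $\eps=(\log(2d)/n)^{1/(2+\kappa)}\le1$, and use the leaf-size rule with $k=\lceil n\eps^\kappa\rceil$. Then
\[
\sup_x\E\bigl(H(x)-f(x)\bigr)^2\le CK^a\Bigl(\frac{\log(2d)}{n}\Bigr)^{2/(2+\kappa)},
\]
and the same bound holds for a single tree.
\end{enumerate}
\end{theo}

The tuning in (a) does not involve $\beta$, $F$ or $K$. By Theorem~\ref{thm:lower}, no estimator has a better rate on any neighborhood of $f$. This applies to (a) with $\lambda\asymp\log(n)/n$ when $d\le n^{O(1)}$, and to (b) when $d$ is bounded. For larger $d$, we do not claim that the dependence on $\log d$ is optimal.

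Our second result says that only the main effects need to be generic, while the interactions may be chosen by an adversary. Let $\phi(t)=(1-|t|)_+$, and let the $\xi_{j\ell i}$ be independent fair signs. Define
\begin{equation}\label{eq:W}
W(z)=\sum_{j=1}^q\sum_{\ell\ge1}\ell^{-2}\,2^{-\ell\beta_j}\sum_{i\text{ odd},\ 0<i<2^\ell}\xi_{j\ell i}\,\phi(2^\ell z_j-i).
\end{equation}
Each level has norm $O(\ell^{-2})$, so $\|W\|$ is bounded by a constant. Following \cite{HSY}, a Borel subset of $\cH$ is \emph{prevalent} if some compactly supported probability measure gives full mass to all of its translates. This is the usual meaning of ``almost every function''.

\begin{theo}\label{thm:smoothed}
Let $\beta\in(0,1]^q$, $f_0\in\cH$ and $\sigma,\eta\in(0,1]$. With probability at least $1-\eta$ over $W$, the function $f=f_0+\sigma W$ satisfies conclusions (a) and (b) of Theorem~\ref{thm:main} with
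\[
K=C\bigl(\sigma^{-1}\log(n/\eta)\bigr)^a.
\]
This holds simultaneously for all $n$, all $d$, and all distributions with regression function $f$ that satisfy Assumptions~\ref{as:design} and~\ref{as:indep}. Furthermore, there is a prevalent set of $f\in\cH$ for which both conclusions hold with $K=C_f(\log n)^a$.
\end{theo}

The closest earlier work concerns the sufficient impurity decrease (SID) condition of Chi, Vossler, Fan and Lv \cite{CVFL}. It requires that in every box some split remove a fixed fraction of the variance of $f$. Under SID, \cite{CVFL} and Mazumder and Wang \cite{MW} obtain polynomial rates whose exponent depends on that fraction, and they verify SID for particular families of functions. Xu, Cai and Tan \cite{XCT} show that the threshold rule is pointwise minimax up to logarithms under SID and, in several dimensions, further structural conditions. They also allow spatially varying smoothness, which we do not. Vu and Watson \cite{VW} obtain minimax rates up to logarithms under a spectral gain condition. Each of these papers assumes that greedy splits make progress. Here this is a conclusion. The variance of $f$ on $B$ is at most $(qF\rho(B))^2$, so a $K$-visible function satisfies SID with fraction $(qFK)^{-2}$ under Assumption~\ref{as:design}. To our knowledge, neither the genericity of SID nor the minimax optimality of CART on a generic subset of a smoothness class was previously known.

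Smoothed analyses of greedy trees have so far perturbed a product distribution on binary features, with both positive \cite{BDM} and negative \cite{BLQT} outcomes. The known failures of CART, for pure interactions \cite{TKB} and for constant functions \cite{CKT}, occur at functions that are not visible.

\subsection{From Post-Selection Inference to Confidence Bands}

The intervals of \cite{WW} cover the population mean of each leaf. For visible functions, a leaf that CART declines to split must also have small bias, so intervals of the same form cover $f$ itself.

\begin{coro}\label{cor:band}
In the setting of Theorem~\ref{thm:main}(a), with probability at least $1-(nd)^{-2}$,
\[
|T(x)-f(x)|\le CK\sqrt{\lambda/\hmu(L(x))}\le CK^a\lambda^{1/(2+\kappa)}\qquad\text{for all }x.
\]
\end{coro}

Replacing $CK$ by any diverging sequence gives a computable band whose coverage tends to one at every $f\in\cV$. Visibility thus plays the role of the self-similarity conditions used for adaptive confidence bands. Those conditions are known to be generic \cite{GN,Bull}, and we borrow this point of view. They ask for large wavelet coefficients at every scale, which does not by itself give any signal to an axis-aligned split.

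\subsection{Greedy vs.\ Optimal Trees}

Trees found by global optimization are minimax up to logarithms on entire smoothness classes \cite{XGT}. On $\cV$, global optimization can gain only a constant factor.

\begin{coro}\label{cor:opt}
In the setting of Theorem~\ref{thm:main}(a), let $m$ be the number of leaves of $T$. With probability at least $1-(nd)^{-2}$,
\[
\sup_x|T(x)-f(x)|\le CK^a\inf_{T'}\|T'-f\|_{L^2(\mu)},
\]
where $T'$ ranges over all functions that are constant on each of $m$ boxes partitioning $[0,1]^d$.
\end{coro}

\section{Convergence of High-Dimensional Trees and Forests}\label{sec:forests}

Visibility holds for all designs in $\cP$ at once, so it is not destroyed by splits on features that are correlated with $Z$. This allows us to drop Assumption~\ref{as:indep}. In the results below, $d$ and the design may change with $n$.

\begin{theo}\label{thm:dep}
Suppose that Assumption~\ref{as:design} holds with $f\in\cV$. Use the threshold rule with $\lambda\to0$ and $n\lambda/\log(nd)\to\infty$. For every $\eta>0$ there is a constant $C_\eta$ such that, for all large $n$, with probability at least $1-(nd)^{-2}$,
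\begin{equation}\label{eq:typical}
\mu\bigl\{x:|T(x)-f(x)|>C_\eta\lambda^{1/(2+\kappa)}\bigr\}\le\eta .
\end{equation}
\end{theo}

Breiman's forests \cite{Breiman} examine only a random subset of the features at each node. We adopt the common convention that further features are drawn if none of the candidates admits a valid split.

\begin{theo}\label{thm:mtry}
Suppose that Assumption~\ref{as:design} holds, $f$ is $K$-visible, and $\log d\le n^{1/6}$. Grow a forest using the leaf-size rule with $k=\lceil n^{2/3}\rceil$, drawing at least $\gamma d$ candidate features at each node for a fixed $\gamma\in(0,1]$. For all large $n$,
\[
\E\|H-f\|^2_{L^2(\mu)}\le Cn^{-c\gamma/K^2}.
\]
\end{theo}

Given SID, Theorem~\ref{thm:mtry} follows from the contraction argument of \cite{CVFL,MW}. What is new is that it applies to an open and dense set of functions. We do not obtain the minimax exponent when $\gamma<1$.

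A visible function varies at every location and scale, as a typical element of $\cH$ does. One may therefore wonder whether roughness is what makes greedy splitting work. The next result covers functions that are as smooth as we like, and it perturbs only finitely many coefficients.

\begin{theo}\label{thm:smooth}
Let $f_0$ be continuously differentiable on $[0,1]^q$, and fix $p\in\cP$. For Lebesgue-almost every array $(b_{ji})$, the function
\[
f(z)=f_0(z)+\sum_{j=1}^q\sum_{i=1}^{2q-1}b_{ji}z_j^i
\]
has the following property. If $Z$ has density $p$, Assumption~\ref{as:indep} holds, and $\lambda$ is as in Theorem~\ref{thm:dep}, then \eqref{eq:typical} holds with $\kappa=q$.
\end{theo}

\subsection{Proof Sketch}

Theorems~\ref{thm:dep} and~\ref{thm:smooth} have a two-stage proof. After a bounded number of splits, most of the probability lies in small nodes. Inside a small node, correlated irrelevant features can no longer compete with relevant ones, and a smooth function is nearly linear. The analysis behind Theorem~\ref{thm:main} then applies. The first stage is the following lemma, which uses the event $\cE$ and the notation of Section~\ref{sec:theory}.

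\begin{lemm}\label{lem:coarse}
Let $\lambda$ be as in Theorem~\ref{thm:dep}, and fix $r,\eta,g_0\in(0,1)$. Suppose that $G(A)\ge g_0$ whenever $\rho(A)\ge r$ and $\mu(A)>0$. Then there are $t$ and $\alpha>0$, not depending on $n$, with the following property for all large $n$. On $\cE$, the nodes of depth at most $t$, mass at least $\alpha$ and radius less than $r$ cover a set of $\mu$-measure at least $1-\eta$.
\end{lemm}

\section{Theoretical Development}\label{sec:theory}

We first show that visibility is generic. We then show that it forces CART to keep its nodes well shaped until they reach the minimax scale.

\subsection{Notation}

Write a box as $A=A_Z\times A_U$. Let $w_j$ and $\rho(A)$ be the widths and the radius of $A_Z$. If $\mu(A)>0$, the density $p_A$ of $Z$ given $U\in A_U$ is a mixture of elements of $\cP$, and so lies in $\cP$. For a split of $A$, put
\[
\pi_\pm=\frac{\mu(A_\pm)}{\mu(A)},\qquad \Delta=\bar f_{A_+}-\bar f_{A_-},\qquad g=\sqrt{\pi_-\pi_+}\,|\Delta|=\frac{\Gamma}{\sqrt{\mu(A)}}.
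\]
The largest $g$ over splits on relevant features is $G(A)=G_f(A_Z,p_A)$, and we set $\Gamma^*(A)=\sqrt{\mu(A)}\,G(A)$. A split is \emph{good} if $g\ge G(A)/2$. A box has \emph{order} $s$ if it constrains at most $s$ coordinates. If $\hmu(A)=0$ we set $\bar Y_A=0$, and if $\mu(A)=0$ we let $\bar f_A$ be any value of $f$ on $A$.

\subsection{Constructing Visible Functions}

Fix a coordinate $j$, and write $z=(t,z')$ with $t=z_j$. A \emph{window} $J$ with step $h$ is an interval made of $m$ consecutive pieces $[t_i-h,t_i+h]$. Its second differences are
\[
D_if(z')=f(t_i,z')-\tfrac12f(t_i-h,z')-\tfrac12f(t_i+h,z').
\]
The next lemma turns a contrast of constant sign into a gain, for every design.

\begin{lemm}\label{lem:contrast}
Let $\|f\|\le F$, $\delta>0$ and $c_0=1/(4F\zeta^2)$. Suppose that the $j$-th side of $B$ contains a window $J$ with $|J|\le c_0\delta$, and that there are signs $\xi_1,\dots,\xi_m$ with
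\begin{equation}\label{eq:contrast}
\frac1m\sum_{i=1}^m\xi_iD_if(z')\ge\delta h^{\beta_j}\qquad\text{for every $z'$ in the cross-section of $B$}.
\end{equation}
Then $G_f(B,p)\ge c\,\delta^{1+1/\beta_j}(h/w_j)^{1+\beta_j}w_j^{\beta_j}$ for all $p\in\cP$.
\end{lemm}

To obtain \eqref{eq:contrast}, we add tents with signs $\xi_i$ that are nearly uncorrelated with the second differences of the original function, for all $z'$ simultaneously. Random signs achieve this once $m$ exceeds the logarithm of the number of distinguishable values of $z'$. Using the same signs across the whole cube costs a logarithm. Choosing them locally, on a sparse sequence of scales, costs only a constant.

\begin{theo}\label{thm:generic}
Let $f_0\in\cH$ and $\sigma,\eta\in(0,1]$. Here constants may depend on $\|f_0\|$.
\begin{enumerate}
\item[(a)] If all $\beta_j<1$, there is a $C\sigma^{-a}$-visible function $f$ with $\|f-f_0\|\le C\sigma$.
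\item[(b)] For any $\beta$, with probability at least $1-\eta$, the function $f=f_0+\sigma W$ satisfies
\[
G_f(B,p)\ge c\,\rho(B)\Bigl(\frac1\sigma\log\frac{e}{\sigma\eta\rho(B)}\Bigr)^{-a}\qquad\text{for all $B$ and all $p\in\cP$}.
\]
\end{enumerate}
\end{theo}

\subsection{Controlling the Greedy Splits}

A split with a large gain can be neither very lopsided nor made across a short side.

\begin{lemm}\label{lem:geom}
Under Assumption~\ref{as:design}, let $\mu(A)>0$ and $\rho=\rho(A)$.
\begin{enumerate}
\item[(i)] The ratio of $\mu(A)$ to $\mathbb P(U\in A_U)\prod_jw_j$ lies in $[\zeta^{-1},\zeta]$, so $\mu(A)\le\zeta\rho^\kappa$. The oscillation of $f$ on $A$ is at most $qF\rho$.
\item[(ii)] A split on an irrelevant feature has $g\le C\rho^2$. Under Assumption~\ref{as:indep}, it has $g=0$.
\item[(iii)] If a split on a relevant feature $j$ has $g\ge\rho/(2K)$, then $\pi_\pm\ge c/K^2$, and the $j$-th width $w$ of either child satisfies $w^{\beta_j}\ge\theta\rho$, where $\theta=c/K^3$.
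\end{enumerate}
\end{lemm}

Call $A$ \emph{round} if $\min_jw_j^{\beta_j}\ge\theta\rho(A)$. By (iii), if a round node $A$ with $G(A)\ge\rho(A)/K$ receives a good split on a relevant feature, then each child $A'$ satisfies
\begin{equation}\label{eq:round}
\min_jw_j(A')^{\beta_j}\ge\theta\rho(A).
\end{equation}
In particular the children are round, with the same $\theta$. The distortion does not accumulate with depth.

We also need concentration. Put $m(R)=\max\{\mu(R),\hmu(R)\}$, and call a box $R$ \emph{$\nu$-accurate} if
\[
\bigl|\sqrt{\hmu(R)}-\sqrt{\mu(R)}\bigr|\le\nu\qquad\text{and}\qquad\sqrt{m(R)}\,|\bar Y_R-\bar f_R|\le\nu .
\]
Let $\dev(R)$ be the largest difference between the empirical and the true probability of $\{X\in R,\ Y>y\}$ over all real $y$.

\begin{lemm}\label{lem:conc}
The following hold for any design, with or without the bootstrap. The constant $C$ in this lemma is universal.
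\begin{enumerate}
\item[(i)] Every box $R$ with $m(R)>0$ is $4M\dev(R)/\sqrt{m(R)}$-accurate. If both children of a split are $\nu$-accurate, then $|\hG-\Gamma|\le6M\nu$.
\item[(ii)] On an event $\cE$ of probability at least $1-(nd)^{-2}$, for all $s\ge1$, every box of order $s$ is $\nu_s$-accurate, where $\nu_s=CM\sqrt{s\log(nd)/n}$.
\item[(iii)] Fix a box $N$ and $s,u\ge1$, and put $v=s\log(2d)+u$. With probability at least $1-e^{-u}$, every box $R\subseteq N$ of order $s$ has $\dev(R)\le C(\sqrt{\mu(N)v/n}+v/n)$.
\end{enumerate}
\end{lemm}

Part (ii) is a standard form of adaptive concentration. The comparison of gains on the square-root scale, and the idea of using good splits to turn the threshold into a bandwidth, are from \cite{XCT}. The local bound (iii) is what removes $\log n$ from Theorem~\ref{thm:main}(b).

\begin{prop}\label{prop:thr}
Suppose that Assumption~\ref{as:design} holds and $\cE$ occurs. Use the threshold rule with $24M\nu_{q+s+1}\le\sqrt\lambda\le1$. Let $A^0$ be a node that constrains at most $s$ irrelevant coordinates, and let $K\ge1/\mu(A^0)$. Suppose that every box $A\subseteq A^0$ with $A_U=A^0_U$, $\mu(A)>0$ and $\rho(A)\ge1/n$ has $G(A)\ge\rho(A)/K$ and has no good split on an irrelevant feature. Then no irrelevant feature is used below $A^0$, and every leaf $L\subseteq A^0$ satisfies
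\[
\hmu(L)\ge cK^{-a}\lambda^{\kappa/(2+\kappa)},\qquad \sup_L|T-f|\le CK\sqrt{\lambda/\hmu(L)}\le CK^a\lambda^{1/(2+\kappa)}.
\]
\end{prop}

\begin{prop}\label{prop:leaf}
Suppose that Assumptions~\ref{as:design} and~\ref{as:indep} hold and that $f$ is $K$-visible above $1/n$. Take $\eps$ and $k$ as in Theorem~\ref{thm:main}(b). For every $x$ and every $u\ge1$,
\[
\mathbb P\bigl(|T(x)-f(x)|>C(Ku)^a\eps\bigr)\le e^{-u}.
\]
\end{prop}

\subsection{Proofs of the Results of Section~\ref{sec:main}}

For fixed $B$ and $p$, the map $f\mapsto G_f(B,p)$ is a seminorm bounded by $q\|f\|\rho(B)$. Hence every function within distance $1/(2qK)$ of a $K$-visible function is $2K$-visible, and $\cV$ is open. It is dense by Theorem~\ref{thm:generic}(a).

Now let $f$ be $K$-visible above $1/n$. By Lemma~\ref{lem:geom}(ii), Proposition~\ref{prop:thr} applies to the root with $s=0$, provided that $\Lambda$ is a large enough multiple of $qM^4$. This proves the first claim of Theorem~\ref{thm:main}(a) and Corollary~\ref{cor:band}. Integrating the tail bound of Proposition~\ref{prop:leaf} proves (b) for a tree. The bounds for forests follow from Jensen's inequality and $|T-f|\le2M$.

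We used visibility only above $1/n$, so Theorem~\ref{thm:generic}(b) gives the first part of Theorem~\ref{thm:smoothed}. For the second part, consider the set of $f$ for which, for some $C_f$,
\[
G_f(B,p)\ge\frac{\rho(B)}{C_f\log^a(e/\rho(B))}\qquad\text{for all $B$ and $p$}.
\]
It is a countable union of closed sets, and it contains $f_0+W$ almost surely for every $f_0$. The series \eqref{eq:W} converges in $\cH$ uniformly in the signs, so the law of $W$ has compact support. The set is therefore prevalent.

Finally, consider Corollary~\ref{cor:opt}. The lower bound on $\hmu(L)$ gives $m\le CK^a\lambda^{-\kappa/(2+\kappa)}$, so the error of $T$ is at most $CK^am^{-1/\kappa}$. On the other hand, every box of positive mass has
\[
\Var(f\mid A)\ge G(A)^2\ge\rho(A)^2/K^2\ge cK^{-2}\mu(A)^{2/\kappa}.
\]
By convexity, any partition into $m$ boxes has squared approximation error at least $cK^{-2}m^{-2/\kappa}$. \qed

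\section{Lower Bounds}\label{sec:lower}

Some exceptional set is unavoidable in Theorem~\ref{thm:main}. Take a uniform design and $f(z)=(z_1-\frac12)(z_2-\frac12)$. Every split of the root has $\Gamma=0$, so on $\cE$ the threshold rule returns a constant.

Removing the exceptional set does not make the problem easier, because the classical lower bounds \cite{Stone} hold on every open set.

\begin{theo}\label{thm:lower}
Let $X$ be uniform and $Y\in\{-M,M\}$. Let $\mathcal U\subseteq\cH$ be a nonempty open set of functions with $\sup|f|<M$. There is $c_{\mathcal U}>0$ such that, for all large $n$, every estimator $\hat f$ satisfies
\[
\sup_{f\in\mathcal U}\E\sup_x|\hat f-f|^2\ge c_{\mathcal U}\Bigl(\frac{\log n}{n}\Bigr)^{2/(2+\kappa)},\qquad
\sup_{f\in\mathcal U}\E\|\hat f-f\|^2_{L^2(\mu)}\ge c_{\mathcal U}\,n^{-2/(2+\kappa)}.
\]
\end{theo}

\begin{proof}
Fix $f_0\in\mathcal U$. For small $r$, take $m\asymp r^{-\kappa}$ disjoint boxes with widths $r^{1/\beta_j}$. On each, place a product of tents of height $\delta r$. The sum of any subset of these bumps has norm at most $C\delta$. For a small fixed $\delta$, adding it to $f_0$ therefore gives an element of $\mathcal U$ whose absolute value is bounded away from $M$. Adding or removing one bump changes the law of the sample by a Kullback--Leibler divergence of order at most $nr^{2+\kappa}$.

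Apply Fano's lemma to the $m$ single bumps, with $nr^{2+\kappa}$ a small multiple of $\log n$. This gives the first bound. Apply Assouad's lemma to all subsets, with $nr^{2+\kappa}$ a small constant. This gives the second. See \cite[Chapter 2]{Tsybakov} for both lemmas.
\end{proof}

\appendix

\section{Visible Functions}

\subsection{Proof of Lemma~\ref{lem:contrast}}

Write $\beta=\beta_j$. Let $\bar f$ be the mean of $f$ on $B$ under $p$, and put $u=f-\bar f$, so that $|u|\le2F$. Suppressing $z'$, we have
\[
D_i(up)=p(t_i)D_if+u(t_i)D_ip-\tfrac12\sum_\pm\bigl(u(t_i\pm h)-u(t_i)\bigr)\bigl(p(t_i\pm h)-p(t_i)\bigr).
\]
Since $|D_ip|\le\zeta h^2/2$, the last two terms together are at most $2F\zeta h^{1+\beta}\le F\zeta|J|h^\beta$ in absolute value. Since $|D_if|\le Fh^\beta$, replacing $p(t_i)$ by $p(t_1)$ costs at most $F\zeta|J|h^\beta$. By \eqref{eq:contrast}, for every $z'$ in the cross-section,
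\[
\frac1m\sum_i\xi_iD_i(up)(z')\ge\frac{\delta h^\beta}{\zeta}-2F\zeta|J|h^\beta\ge\frac{\delta h^\beta}{2\zeta}.
\]

Let $\Psi(t)$ be the average of $(up)(t,z')$ over the cross-section. Averaging the last display gives $|D_i\Psi|\ge\delta h^\beta/(2\zeta)$ for some $i$. Hence $|\Psi|\ge\delta h^\beta/(4\zeta)$ at some point of $J$. The function $\Psi$ is $\beta$-H\"older with constant $3F\zeta$, and \eqref{eq:contrast} forces $\delta\le F$. So $\Psi$ has constant sign and $|\Psi|\ge\delta h^\beta/(8\zeta)$ on a subinterval of $J$ of length
\[
h'=h\bigl(\delta/(24F\zeta^2)\bigr)^{1/\beta}\le h.
\]
Let $I(\tau)$ be the integral of $\Psi$ from the left end of the $j$-th side to $\tau$. At one endpoint $\tau$ of this subinterval, $|I(\tau)|\ge h'\delta h^\beta/(16\zeta)$. If $\bar p\le\zeta$ is the average of $p$ on $B$, the split at $\tau$ satisfies
\[
g\ge\pi_-\pi_+|\Delta|=\bigl|\Cov(f(Z),1\{Z_j\le\tau\})\bigr|=\frac{|I(\tau)|}{w_j\bar p}\ge\frac{h'\delta h^\beta}{16\zeta^2w_j}.
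\]
This is the claimed bound. \qed

\subsection{Proof of Theorem~\ref{thm:generic}(a)}

Let $b\ge9$ be an integer, to be chosen below. A \emph{type} is a pair $(j,s)$, consisting of a direction $j\le q$ and a shift $s\in\{0,1\}^q$. Number the types $1,\dots,N$, where $N=q2^q$. For $v\ge0$ and $1\le\iota\le N$, level $\ell=Nv+\iota$ has type number $\iota$, say $(j,s)$, and scales
\[
r=r_\ell=b^{-\ell-N-1},\qquad \bar r=b^{-Nv},\qquad h=r^{1/\beta_j},\qquad u_l=\bar r^{1/\beta_l}\quad(l\ne j).
\]
Note that $1\le\bar r/r\le b^{2N+1}$.

\paragraph{The perturbation at one level.}
Starting from $0$, fill the $j$-th axis with as many consecutive windows of step $h$ and $b$ pieces as fit in $[0,1]$. Cover the other coordinates by the \emph{tiles}
\[
\prod_{l\ne j}\bigl[(6n_l+3s_l)u_l,\ (6n_l+3s_l+6)u_l\bigr],\qquad n_l\in\mathbb Z.
\]
The \emph{core} of a tile is obtained by removing $u_l$ from both ends of each side. In units of $u_l$, the cores for the two values of $s_l$ are $[1,5]+6\mathbb Z$ and $[4,8]+6\mathbb Z$. Hence every box with widths at most $u_l$ lies in a core for some shift $s$. The grids depend only on $v$ and $s$, so this shift is available among the levels $Nv+1,\dots,Nv+N$.

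For a tile $S$, let $\chi_S$ equal one on the core, vanish off the interior of $S$, take values in $[0,1]$, and be $1/u_l$-Lipschitz in coordinate $l$. A product of trapezoids will do. When $q=1$ there is one trivial tile, with $\chi_S=1$. For signs to be chosen, set
\[
g_\ell(t,z')=r\sum_{J,S}\chi_S(z')\sum_{i=1}^b\xi_{JSi}\,\phi\Bigl(\frac{t-t_{Ji}}{h}\Bigr),\qquad f_\ell=f_{\ell-1}+\sigma g_\ell,
\]
where $t_{Ji}$ is the center of the $i$-th piece of $J$.

We have $|g_\ell|\le r_\ell$, and $g_\ell$ is $r_\ell^{1-1/\beta_l}$-Lipschitz in every coordinate $l$. Suppose that $z$ and $\tilde z$ differ only in coordinate $l$, and put $y=|z_l-\tilde z_l|^{\beta_l}$. Then
\[
\sum_\ell|g_\ell(z)-g_\ell(\tilde z)|\le\sum_{r_\ell\le y}2r_\ell+\sum_{r_\ell>y}y\,(y/r_\ell)^{1/\beta_l-1}\le C_1y.
\]
Both series are geometric because $\beta_l<1$, and $C_1$ does not depend on $b$ or on the signs. So $f_\ell$ converges uniformly to some $f$ with $\|f-f_0\|\le(C_1+1)\sigma$. All of these functions have norm at most $F=\|f_0\|+C_1+1$.

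\paragraph{Choosing the signs.}
We proceed level by level. Given $f_{\ell-1}$, we claim that for each window $J$ and tile $S$ there are signs with
\begin{equation}\label{eq:uncorr}
\Bigl|\frac1b\sum_{i=1}^b\xi_{JSi}D_if_{\ell-1}(z')\Bigr|\le\frac{\sigma r}{4}\qquad\text{for all }z'\in S\cap[0,1]^{q-1}.
\end{equation}
Take a grid in $S\cap[0,1]^{q-1}$ with spacing $(\sigma r/(16qF))^{1/\beta_l}$ in coordinate $l$. It has at most $(Cb/\sigma)^a$ points, since $\bar r/r\le b^{2N+1}$. Moving $z'$ to a nearest grid point changes each $D_if_{\ell-1}$ by at most $\sigma r/8$. Also $|D_if_{\ell-1}|\le Fr$. For random signs, Hoeffding's inequality bounds the probability that the average in \eqref{eq:uncorr} exceeds $\sigma r/8$ at some grid point by
\[
2(Cb/\sigma)^a\exp\bigl(-b\sigma^2/(128F^2)\bigr).
\]
This is less than one for $b=\lceil C_2\sigma^{-3}\rceil$ with $C_2$ large, which proves the claim. We also take $C_2$ large enough that $2/b\le c_0\sigma/2$.

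For $z'$ in the core of $S$, we have $D_ig_\ell(z')=r\xi_{JSi}$. All later levels together have supremum norm at most $\sigma r/(b-1)$, so they change each second difference by at most $\sigma r/4$. By \eqref{eq:uncorr}, the limit $f$ satisfies \eqref{eq:contrast} on the core of $S$ with $\delta=\sigma/2$.

\paragraph{Visibility.}
Let $B$ have radius $\rho=w_j^{\beta_j}$, and choose $v$ with $b^{-N(v+1)}<\rho\le b^{-Nv}$. The other widths of $B$ are at most $u_l$, so its cross-section lies in a core for some shift $s$. Consider the level of type $(j,s)$ among $Nv+1,\dots,Nv+N$. It has $b^{-2N-1}\le r/\rho\le b^{-2}$, and therefore $b^{-a}\le h/w_j\le b^{-2}$. Its windows have length $2bh\le2w_j/b$. This is at most $w_j/2$, so the $j$-th side of $B$ contains a window. It is also at most $c_0\delta$. Lemma~\ref{lem:contrast} gives $G_f(B,p)\ge c\sigma^ab^{-a}\rho$ for all $p\in\cP$, and $b\le C\sigma^{-3}$. \qed

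\subsection{Proof of Theorem~\ref{thm:generic}(b)}

Let $F$ bound $\|f_0\|+\|W\|$. At level $\ell$, put
\[
h=2^{-\ell},\qquad\delta_\ell=\frac{\sigma}{2\ell^2},\qquad m_\ell=\Bigl\lceil C_3\,\delta_\ell^{-2}\Bigl(\ell+\log\frac1{\sigma\eta}\Bigr)\Bigr\rceil .
\]
Consider all windows in direction $j$ formed by the supports of $m_\ell$ consecutive tents of level $\ell$. On each piece, the coarser levels of $W$ are affine in $t$. The finer levels vanish at the three points used by $D_i$, and the terms in other directions do not depend on $t$. Hence $D_i(\sigma W)=2\delta_\ell h^{\beta_j}\xi_i$, where $\xi_i$ is the sign of the $i$-th tent in the window.

There is a grid of at most $(C2^\ell/\delta_\ell)^\kappa$ points $z'\in[0,1]^{q-1}$ that determines every $D_if_0$ to within $\delta_\ell h^{\beta_j}/2$. At one grid point and for one window, Hoeffding's inequality gives
\[
\mathbb P\Bigl(\Bigl|\frac1{m_\ell}\sum_i\xi_iD_if_0(z')\Bigr|>\frac{\delta_\ell h^{\beta_j}}2\Bigr)\le2\exp\Bigl(-\frac{m_\ell\delta_\ell^2}{8F^2}\Bigr).
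\]
There are at most $q2^\ell$ windows at level $\ell$. For large $C_3$, a union bound over windows and grid points gives failure probability at most $\eta2^{-\ell}$. So with probability at least $1-\eta$, the function $f$ satisfies \eqref{eq:contrast} with $\delta=\delta_\ell$, for all levels, all windows and all $z'$.

Given $B$ with $\rho=w_j^{\beta_j}$, let $\ell$ be the smallest level with $4m_\ell2^{-\ell}\le c_0\delta_\ell w_j$. Then $2\le\ell\le Cy$, where $y=\log(e/(\sigma\eta\rho))$. The $j$-th side of $B$ contains a window of this level, and its length is at most $c_0\delta_\ell$. By minimality, $h/w_j\ge c\delta_\ell/m_\ell\ge c(\sigma/y)^a$. Lemma~\ref{lem:contrast} completes the proof. \qed

\section{Geometry and Concentration}

\subsection{Proof of Lemma~\ref{lem:geom}}

Part (i) is immediate from the bounds on $p_A$ and the definition of $\rho$.

For (ii), we may assume that both children have positive mass. In either child, $Z$ has a density on $A_Z$ proportional to an element of $\cP$. Since $w_j\le\rho$, its ratio to the uniform density is within $q\zeta^2\rho$ of one. So both child means are within $q\zeta^2\rho\cdot qF\rho$ of the uniform average of $f$ on $A_Z$. Under Assumption~\ref{as:indep}, the two densities coincide.

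For (iii), the bound $|\Delta|\le qF\rho$ gives $\pi_\pm\ge\pi_-\pi_+\ge c/K^2$. Next, $\E[f\mid X\in A,\ Z_j=t]$ is the ratio of the cross-sectional averages of $fp_A$ and of $p_A$. The numerator is bounded and $\beta_j$-H\"older in $t$, and the denominator is Lipschitz and at least $1/\zeta$. So the ratio is $\beta_j$-H\"older with constant $C$. As $\Delta$ is a difference of two averages of this ratio, $|\Delta|\le Cw_j^{\beta_j}$, and hence $w_j^{\beta_j}\ge c\rho/K$. Finally, each child has $w\ge\zeta^{-2}\pi_\pm w_j$, so $w^{\beta_j}\ge\zeta^{-2}\pi_\pm w_j^{\beta_j}\ge c\rho/K^3$. \qed

\subsection{Proof of Lemma~\ref{lem:conc}}

(i) Write $\hat P$ and $P$ for the empirical and true laws of $(X,Y)$. For $|y|\le M$, the identity $Y-y=\int_{-M}^M1\{Y>t\}\,dt-(M+y)$ gives
\[
\bigl|(\hat P-P)\bigl((Y-y)1\{X\in R\}\bigr)\bigr|\le4M\dev(R).
\]
Taking $y=\bar f_R$ and then $y=\bar Y_R$ shows that $m(R)|\bar Y_R-\bar f_R|\le4M\dev(R)$. Also $|\sqrt{\hmu}-\sqrt\mu|\le\dev(R)/\sqrt{m(R)}$. This proves the first claim.

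For the second, write $\Gamma=\omega\bigl(\sqrt{\mu(A_-)},\sqrt{\mu(A_+)}\bigr)|\Delta|$ with $\omega(x,y)=xy/\sqrt{x^2+y^2}$, and likewise for $\hG$. The function $\omega$ is $1$-Lipschitz in each argument and is at most $\min(x,y)$. Hence $|\hG-\Gamma|\le2\nu\cdot2M+2\nu\le6M\nu$.

(ii) We use the relative deviation inequalities of Vapnik and Chervonenkis \cite[Theorem 5.1]{BBL}. Suppose that a class of sets has shatter coefficient $\mathbb S$ on $2n$ points, and let $P_n$ be the empirical law of $n$ independent draws from any law $P$. Then with probability at least $1-\delta$, every set $S$ in the class satisfies
\[
\frac{|P_n(S)-P(S)|}{\sqrt{\max\{P_n(S),P(S)\}}}\le2\sqrt{\frac{\log\mathbb S+\log(8/\delta)}{n}}.
\]
The left side dominates $|\sqrt{P_n(S)}-\sqrt{P(S)}|$. For the sets $S=\{X\in R,\ Y>y\}$ with $R$ of order $s$, we have $\mathbb S\le d^s(2n+1)^{2s+1}$. Take $\delta=2^{-s-1}(nd)^{-2}$ and a union bound over $s$. For the bootstrap, apply the same bound once more, conditionally on the sample and with $P_n$ in place of $P$. In both cases,
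\[
\Bigl|\sqrt{\hat P(S)}-\sqrt{P(S)}\Bigr|\le C\sqrt{s\log(nd)/n}.
\]
Therefore $\dev(R)\le C\sqrt{m(R)\,s\log(nd)/n}$, and (i) applies. Boxes with $m(R)=0$ are trivially accurate.

(iii) Condition on the number $n_N$ of observations in $N$. These are independent draws from $P(\cdot\mid N)$. For each of the at most $d^s$ choices of coordinates, the sets $S$ form a class of VC dimension at most $2s+2$. For a class of VC dimension $V$ and a sample of size $n_N$, the largest deviation of a count from its mean is at most $C\sqrt{n_N(V+x)}$ with probability at least $1-e^{-x}$ \cite[Section 3]{BBL}. By a union bound, all counts are within $C\sqrt{n_Nv}$ of $n_NP(S\mid N)$, except with probability $e^{-u}/4$. By Bernstein's inequality, $|n_N-n\mu(N)|\le C(\sqrt{n\mu(N)v}+v)$, except with probability $e^{-u}/4$. These two bounds give the claim for the original sample. For the bootstrap, repeat the argument with $P_n$ in place of $P$, using $n_N/n\le C(\mu(N)+v/n)$. \qed

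\section{The Two Stopping Rules}

\subsection{Proof of Proposition~\ref{prop:thr}}

Put $\eps=\lambda^{1/(2+\kappa)}$ and $\nu=\nu_{q+s+1}$. Since $\mu(A^0)\ge1/K$, every width of $A^0_Z$ is at least $1/(\zeta K)$, and so is $\mathbb P(U\in A^0_U)$. Decreasing the constant in $\theta$ if necessary, $A^0$ is round. We show by induction that every node $A\subseteq A^0$ is round and has $A_U=A^0_U$.

For such a node, every split has $|\hG-\Gamma|\le6M\nu\le\sqrt\lambda/4$. Suppose that $A$ is split. The chosen split maximizes $\hG$ and has $\hG\ge\sqrt\lambda$, so
\[
\Gamma\ge\tfrac34\hG\qquad\text{and}\qquad\Gamma^*(A)\le\tfrac54\hG.
\]
It is therefore good. By Lemma~\ref{lem:geom}(i), $\frac34\sqrt\lambda\le\Gamma\le C\rho(A)^{1+\kappa/2}$. Hence $\rho(A)\ge c\eps\ge1/n$ for $n\ge n_0$. By hypothesis the split is on a relevant feature, and \eqref{eq:round} applies. This completes the induction. It also shows that each child has mass at least $cK^{-1}(\theta\eps)^\kappa$. Together with $\mu(A^0)\ge1/K$, this gives $\mu(L)\ge cK^{-a}\eps^\kappa$ for every leaf $L\subseteq A^0$.

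If $L$ is the root, then $\hmu(L)=\mu(L)=1$. Otherwise $L$ was created by a split with $\sqrt\lambda\le\hG\le2M\sqrt{\hmu(L)}$, so $\sqrt{\hmu(L)}\ge12\nu$. By accuracy, $\mu(L)$ and $\hmu(L)$ then agree to within a factor of two. This proves the bound on $\hmu(L)$.

Since $L$ was not split, $\Gamma^*(L)\le\frac54\sqrt\lambda$. If $\rho(L)\ge1/n$, this gives $\sqrt{\mu(L)}\,\rho(L)\le2K\sqrt\lambda$. The same inequality is trivial if $\rho(L)<1/n$. For $x\in L$, we conclude that
\[
|T(x)-f(x)|\le\frac{\nu}{\sqrt{\hmu(L)}}+qF\rho(L)\le CK\sqrt{\frac{\lambda}{\hmu(L)}}\le CK^a\eps,
\]
where the last step uses $\lambda=\eps^{2+\kappa}$. \qed

\subsection{Proof of Proposition~\ref{prop:leaf}}

Let $N(\rho)$ be the set of $x'$ with $|x'_j-x_j|^{\beta_j}\le\rho$ for all relevant $j$. It has mass at most $C\rho^\kappa$, and it contains every box through $x$ of radius at most $\rho$. Apply Lemma~\ref{lem:conc}(iii) to $N(2^i\eps)$ for all $i\ge0$ and $s\ge1$, with $u$ replaced by $u+i+s+2$. The total failure probability is at most $e^{-u}$. We have $v/n\le Csu(1+i)\eps^{2+\kappa}$ and $1+i\le C2^{i/2}$. It follows that, for all $\rho\ge\eps$ and every box $R\subseteq N(\rho)$ of order $s$,
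\begin{equation}\label{eq:local}
\dev(R)\le Csu\,(\rho\eps)^{(1+\kappa)/2}.
\end{equation}
If in addition $m(R)\ge\eps^\kappa$, then $R$ is $\nu(\rho,s)$-accurate, where
\[
\nu(\rho,s)=Csu\,\rho^{(1+\kappa)/2}\eps^{1/2}.
\]

Put $b=C_4(Ku)^{a_1}$, with $C_4$ and $a_1$ large. Let $A\ni x$ be a round node that constrains only relevant coordinates and has radius $\rho\ge b\eps$. Since $\eps\ge1/n$, visibility applies to $A$, and
\[
\Gamma^*(A)\ge cK^{-1}\theta^{\kappa/2}\rho^{1+\kappa/2},\qquad \nu:=\nu(\rho,q+1)\le Cu\,b^{-1/2}\rho^{1+\kappa/2}.
\]
By \eqref{eq:round}, the children of the population-optimal split have mass at least $\zeta^{-1}(\theta\rho)^\kappa$. Our choice of $b$ ensures that
\[
\zeta^{-1}(\theta\rho)^\kappa\ge\max\{4\eps^\kappa,\,4\nu^2\}\qquad\text{and}\qquad24M\nu\le\Gamma^*(A).
\]
These children are therefore $\nu$-accurate and have $\hmu\ge\eps^\kappa$. So each contains at least $k$ observations, and the population-optimal split is available to the algorithm. The children of the chosen split have $\hmu\ge k/n\ge\eps^\kappa$, so they are $\nu$-accurate too. The chosen split thus has $\Gamma\ge\Gamma^*(A)-12M\nu\ge\Gamma^*(A)/2$. It is good, it uses a relevant feature by Lemma~\ref{lem:geom}(ii), and its children are round.

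Starting from the root, the path of $x$ therefore reaches a node $A'$ of radius less than $b\eps$ that constrains only relevant coordinates. By \eqref{eq:local} and $\kappa\ge1$, we have $\hmu(A')\le Cub^\kappa\eps^\kappa$. Each later split removes at least $k\ge n\eps^\kappa$ observations. So the leaf $L(x)\subseteq N(b\eps)$ has order $s\le Cub^\kappa$, whichever features those splits use. Since $\hmu(L(x))\ge\eps^\kappa$,
\[
|T(x)-f(x)|\le\nu(b\eps,s)\,\eps^{-\kappa/2}+qFb\eps\le C(Ku)^a\eps. \qed
\]

\section{Dependent Features, Forests and Smooth Functions}

\subsection{Proof of Lemma~\ref{lem:coarse}}

Fix $t\ge4M^2/(\eta g_0^2)$, and put $\alpha_0=(g_0/(4M))^2$. We claim that, for large $n$ and on $\cE$, every node of depth $i<t$ and radius at least $r$ has mass at least $\alpha_0^i$ and receives a good split. Argue by induction on $i$. Such a node has $\Gamma^*\ge\alpha_0^{t/2}g_0$, whereas $\lambda$ and $\nu_t$ tend to zero. So it is split, and the split is good. Then $g\ge g_0/2$ and $|\Delta|\le2M$ give $\pi_\pm\ge\alpha_0$. Since a parent's radius is at least its child's, the claim follows.

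Let $S$ be the union of the nodes of depth $t$ and radius at least $r$. At each depth $i<t$, the ancestors of these nodes cover $S$, and their splits have $\sum\Gamma^2\ge\mu(S)g_0^2/4$. The sum of $\Gamma^2$ over all splits of a tree is at most $\Var(f)\le M^2$. Hence $\mu(S)\le4M^2/(tg_0^2)\le\eta$. Every $x\notin S$ lies in a node of depth at most $t$, radius less than $r$ and mass at least $\alpha=\alpha_0^t$. \qed

\subsection{Proof of Theorem~\ref{thm:dep}}

Let $f$ be $K$-visible. By Lemma~\ref{lem:geom}(ii), we can choose $r\in(0,1)$ such that, in any box of radius $\rho<r$, every split on an irrelevant feature has $g<\rho/(2K)$ and so is not good. Apply Lemma~\ref{lem:coarse} with $g_0=r/K$. Then apply Proposition~\ref{prop:thr} to each of the resulting nodes, with $s=t$ and with $K$ replaced by $\max\{K,1/\alpha\}$. Its condition on $\lambda$ holds for large $n$ because $n\lambda/\log(nd)\to\infty$. \qed

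\subsection{Proof of Theorem~\ref{thm:mtry}}

By Jensen's inequality, it suffices to treat one tree. Condition on a sample in $\cE$, so that only the feature draws are random. Put $t=\lfloor(\log_2n)/20\rfloor$, and call a node \emph{large} if $\mu(A)\ge n^{-1/10}$.

A large node has $\rho(A)\ge\mu(A)/\zeta$, so $\Gamma^*(A)\ge cK^{-1}n^{-3/20}$. This is much larger than $\nu_t=O(n^{-5/12}\sqrt{\log n})$. By Lemma~\ref{lem:geom}(iii), the children of its optimal split have mass at least $cK^{-2}n^{-1/10}$. If the node has depth less than $t$ and $n$ is large, these children contain at least $k$ observations each, and so the node is not a leaf. With probability at least $\gamma$, the optimal feature is a candidate. The chosen split is then good, and
\[
\Gamma^2\ge\mu(A)G(A)^2/4\ge(2qFK)^{-2}\,\mu(A)\Var(f\mid A).
\]

Let $V_i$ be the squared approximation error of the tree truncated at depth $i$. For $i\le t$, this tree has at most $n^{1/20}$ cells, so the cells that are not large contribute at most $M^2n^{-1/20}$ to $V_i$. With $c_1=\gamma(2qFK)^{-2}$, we obtain
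\[
\E V_{i+1}\le(1-c_1)\E V_i+c_1M^2n^{-1/20}\qquad(i<t).
\]
Hence $\E V_t\le M^2(1-c_1)^t+M^2n^{-1/20}$. Further splits do not increase the approximation error. The final tree has at most $n/k$ leaves, each of order $s=\lfloor n/k\rfloor$. Its estimation error is thus
\[
\sum_L\mu(L)(\bar Y_L-\bar f_L)^2\le s\nu_s^2\le Cn^{-1/3}\log(nd)\le Cn^{-1/6}.
\]
Adding the two errors, and $4M^2(nd)^{-2}$ for the complement of $\cE$, proves the claim. \qed

\subsection{Proof of Theorem~\ref{thm:smooth}}

Here all $\beta_j=1$. We establish two properties of $f$, each valid for almost every array $(b_{ji})$.

\paragraph{Large boxes have a useful split.}
Fix $j$, and fix the coefficients in the other directions. Describe a cross-section by its endpoints $v\in[0,1]^{2q-2}$, allowing sides of length zero. Let $m_v(t)$ be the mean of $f(t,\cdot)$ over the cross-section under the weight $p(t,\cdot)$, computed after rescaling the cross-section to the unit cube. Then
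\[
m_v(t)=m_v^0(t)+P(t),\qquad P(t)=\sum_{i=1}^{2q-1}b_{ji}t^i,
\]
where $m_v^0(t)$ is Lipschitz in $v$ and does not involve $P$.

Fix distinct rationals $t_0,\dots,t_{2q-1}\in[0,1]$. The vector $(P(t_i)-P(t_0))_{i\ge1}$ is an invertible linear function of the coefficients of $P$. If $m_v$ takes the same value at all the $t_i$, this vector lies in the image of the Lipschitz map $v\mapsto(m_v^0(t_0)-m_v^0(t_i))_{i\ge1}$. That image is a null subset of $\mathbb R^{2q-1}$. There are countably many choices of the $t_i$. So, for almost every array, no $m_v$ is constant on any interval.

It follows that $\sup_\tau|\Cov(f(Z),1\{Z_j\le\tau\})|$ is positive for every box with $w_j>0$, even if its other sides are degenerate. In rescaled coordinates, this quantity is continuous in the endpoints of the box. It is therefore bounded below on the compact set $\{w_j\ge r\}$, and it is a lower bound for $G$. Thus the hypothesis of Lemma~\ref{lem:coarse} holds for every $r$.

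\paragraph{Most small boxes are visible.}
The set $\{\partial_jf=0\}$ is the level set of $\partial_jf-b_{j1}$ at height $-b_{j1}$, and this function does not involve $b_{j1}$. So the set is null for all but countably many values of $b_{j1}$. Given $\eta$, choose $\delta>0$ such that $\min_j|\partial_jf(Z)|\ge2\delta$ with probability at least $1-\eta/2$.

Let $A^0$ have radius less than $r$ and contain such a point. For small $r$, each $\partial_jf$ has constant sign and absolute value at least $\delta$ on $A^0$. For a box $A\subseteq A^0$, the function $m(t)=\E[f\mid X\in A,\ Z_j=t]$ has derivative
\[
m'(t)=\E[\partial_jf\mid X\in A,\ Z_j=t]+\Cov\bigl(f,\ \partial_j\log p\mid X\in A,\ Z_j=t\bigr).
\]
The covariance is at most $Cr$ in absolute value, which is at most $\delta/2$ for small $r$. So $m$ is monotone, with slope at least $\delta/2$ in absolute value. Splitting the longest side at its midpoint gives $G(A)\ge c\delta\rho(A)$.

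Now apply Lemma~\ref{lem:coarse} with this $r$ and with $\eta/2$. Apply Proposition~\ref{prop:thr} to those resulting nodes that contain a point with $\min_j|\partial_jf|\ge2\delta$. By Assumption~\ref{as:indep}, no split on an irrelevant feature is good there. These nodes cover a set of measure at least $1-\eta$, which proves \eqref{eq:typical}. \qed

\end{document}
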